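# Hirzebruch–Zagier cycles and the main conjecture for twisted triple products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over $\mathbb Q$ and $A$ an elliptic curve over a real quadratic field. For almost all $p$, we bound the $p$-part of the Tate–Shafarevich group of their twisted triple product by a Hirzebruch–Zagier period or index. For ordinary $p$, we prove one divisibility in the three-variable main conjecture and deduce a bound for the Selmer group in arbitrary rank. For a class of base change pairs we also prove the opposite inequalities. For those pairs this gives the full main conjecture, a converse theorem, and the non-vanishing of the Hirzebruch–Zagier class in analytic rank one.

## 1. Introduction

Let $F$ be a real quadratic field, $E$ an elliptic curve over $\mathbb Q$, and $A$ an elliptic curve over $F$. Yifeng Liu [Liu16] studied the Bloch–Kato Selmer group of the rank $8$ motive
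$$\mathsf M=\mathsf h^1(E)(1)\otimes\operatorname{As}\mathsf h^1(A)(1).$$
Under conditions on the conductors, and for almost all $p$, he showed that it has dimension $0$ if $L(0,\mathsf M)\ne0$, and dimension $1$ if a Hirzebruch–Zagier class is non-zero. We make these theorems quantitative, extend them to Hida families and to arbitrary rank, and prove their converses in a base change case.

### 1.1. Main results

We assume throughout that **$E$ and $A$ have no complex multiplication and are not geometrically isogenous.** This follows from [Liu16, Assumption 1.1]: under that assumption, a geometric isogeny would give a quadratic twist of $E$ with good reduction everywhere.

Let $\sigma,\pi$ be the automorphic representations of $E,A$. Put $T_0=T_p(E)\otimes\operatorname{As}T_p(A)(-1)$ and $V=T_0[1/p]$. Let $\Sigma$ be the set of primes $v$ at which $\sigma_v\otimes\pi_v$ has no non-zero $\mathrm{PGL}_2(\mathbb Q_v)$-invariant form. At such primes an invariant form exists for the division algebra [Pra92]. The pair has *even type* if $\#\Sigma$ is odd, and *odd type* otherwise.

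In §3.3 we attach to a *test datum*, that is, a pair of integral eigenforms, a period $\lambda_0\in\mathbb Z_p$ in even type and a class $\kappa_0\in H^1_f(\mathbb Q,T_0)$ in odd type. By [Ich08], some $\lambda_0$ is non-zero if and only if $L(0,\mathsf M)\neq0$. If Liu's class is non-zero, so is some $\kappa_0$.

Let $\mathrm{Sha}_p$ be the quotient of $H^1_f(\mathbb Q,V/T_0)$ by its maximal divisible subgroup. *Good* primes are specified in Definition 2.2; all but finitely many primes are good.

**Theorem 1.1.** *Let $p$ be good.*

1. *If $\lambda_0\ne0$, then $H^1_f(\mathbb Q,V)=0$ and $\operatorname{length}\mathrm{Sha}_p\le2\operatorname{ord}_p\lambda_0$.*
2. *If $\kappa_0\neq0$, then $\dim H^1_f(\mathbb Q,V)=1$ and $\operatorname{length}\mathrm{Sha}_p\le2\operatorname{length}\bigl(H^1_f(\mathbb Q,T_0)/\mathbb Z_p\kappa_0\bigr)$.*

Call $p$ *ordinary* if $E$ and $A$ are ordinary at all places above $p$; it may be split or inert in $F$. Hida theory then gives a normal domain $R$, finite over $\Lambda\simeq\mathbb Z_p[[X_1,X_2,X_3]]$, and a self-dual deformation $T$ over $R$ which specializes to $T_0$ at a point $x_0$. Let $\mathrm{Sel}$ and $\mathcal X$ be its balanced Selmer module and dual Selmer module (§3.1). A test datum now gives $\lambda\in R$, a square root $p$-adic $L$-function, or a class $\kappa\in\mathrm{Sel}$.

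**Theorem 1.2.** *Let $p$ be good and ordinary, and let $\mathfrak P$ be any prime of $R$ of height one.*

1. *If $\lambda\ne0$, then $\mathrm{Sel}=0$, $\mathcal X$ is torsion, and $\operatorname{length}_{\mathfrak P}\mathcal X\le2\operatorname{ord}_{\mathfrak P}\lambda$.*
2. *If $\kappa\ne0$, then $\mathrm{Sel}$ and $\mathcal X$ have rank one, and $\operatorname{length}_{\mathfrak P}\mathcal X_{\rm tor}\le2\operatorname{length}_{\mathfrak P}(\mathrm{Sel}/R\kappa)$.*

Let $(\mathcal O,\mathfrak n)$ be the localization of $R$ at $\ker x_0$. Define $\operatorname{ord}\lambda$ as the supremum of the $j$ with $\lambda\in\mathfrak n^j$. Define $\operatorname{ord}\kappa$ as the supremum of the $j$ such that $\kappa$ vanishes in $H^1(\mathbb Q,T\otimes\mathcal O/\mathfrak n^j)$.

**Theorem 1.3.** *Let $p$ be good and ordinary. Then*
$$\dim H^1_f(\mathbb Q,V)\le\begin{cases}2\operatorname{ord}\lambda&\text{in even type,}\\ 1+2\operatorname{ord}\kappa&\text{in odd type.}\end{cases}$$

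By Lemma 3.3, Liu's two theorems at ordinary primes are the cases of order zero.

### 1.2. The case of base change

One expects these bounds to be exact.

**Conjecture 1.4.** *For almost all $p$, in the setting of Theorem 1.1 or of Theorem 1.2, there is a test datum with the following property. If the Selmer module has rank at most one, then the period or class is non-zero, and the inequalities of that theorem are equalities.*

In rank at least two the period or class vanishes, by the theorems above. So Conjecture 1.4 includes the whole main conjecture. We prove it under the hypothesis of [Liu16, Theorem 1.4], for semistable $E$.

**Theorem 1.5.** *Let $E$ be semistable of conductor $N$. Let $A^\flat$ be an elliptic curve over $\mathbb Q$ without complex multiplication, of conductor prime to $N$, such that $L(2,E\times\operatorname{Sym}^2A^\flat)\neq0$. Let $F$ be any real quadratic field of discriminant prime to $N$, and put $A=A^\flat_F$. Write $a=a_p(E)$ and $b=a_p(A^\flat)$. Then Conjecture 1.4 holds*

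1. *in the setting of Theorem 1.1, for all but finitely many $p$ with $p\nmid a$;*
2. *in the setting of Theorem 1.2, for all but finitely many $p$ with $p\nmid ab(a^2-1)(b^4-1)(a-b^2)$.*

Nothing is assumed about the rank of the twist $E^F$. Although $V$ is reducible here, the family $T$ in (2) is generically irreducible.

**Corollary 1.6.** *In Theorem 1.5, suppose that $(E,A)$ has odd type and $L'(0,\mathsf M)\ne0$. Then Liu's class ${}^p\Delta_{E,A}$ is non-zero for every prime $p$.*

For these pairs, this is one direction of the arithmetic Gan–Gross–Prasad conjecture [Liu16, Conjecture 1.14]. We do not prove Conjecture 1.4 for general $(E,A)$, nor that $\lambda$ or $\kappa$ is always non-zero.

### 1.3. Connection with earlier work

The geometry in §2 and the computations in §4 follow [Liu16]. Level raising as a source of Selmer annihilators is due to Bertolini–Darmon [BD05], and the induction in §5 is modelled on Howard [How06]. Patching over sequences of auxiliary primes is taken from Sweeting [Swe20]. Other triple products are treated in ranks zero and one in [LT20, Wan20].

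The element $\lambda$ is the twisted analogue of Hsieh's balanced theta element [Hsi21]. Families of diagonal and Hirzebruch–Zagier classes appear in [DR17, FJ20], and our norm relation is an instance of Loeffler's open orbit argument [Loe21]. For main conjectures involving factors with complex multiplication, see [CD23]. Applying Skinner–Urban to a level-raised form, as we do in §6, is W. Zhang's idea [Zha14]. A split analogue of Corollary 1.6 is discussed in [DRS12].

### 1.4. Strategy of proof

We show that every eigenfunction on a Shimura set can be raised to a Shimura curve, without any multiplicity one theorem. Liu's congruence formulae can therefore be iterated over $R$. Each step lowers a residual Selmer rank and preserves the difference between the two sides of the desired inequality. At the end this difference is twice the valuation of an integral period, which proves the upper bounds.

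In the base change case we show that the last period is a unit, by comparing it with a period for a second real quadratic field.

### 1.5. Notation and conventions

Fix a finite set $S_0$ of primes containing $2$, the primes ramified in $F$, and those below bad places of $E$ or $A$. Put $S=S_0\cup\{p\}$, and let $\Gamma_S$ be the quotient of $\Gamma_{\mathbb Q}$ unramified outside $S\cup\{\infty\}$. Frobenius elements are arithmetic. For $\ell$ inert in $F$, $a_\ell(A)$ is the trace of $\mathrm{Fr}_\ell^2$. The sign $\doteq$ means equality up to a unit, and $C^\vee$ is the derived dual of a complex.

## 2. Geometry of some Shimura varieties

In this chapter we collect the geometric facts that we use.

### 2.1. Shimura sets, curves and surfaces

Let $n$ be a square-free product of primes $\ell\notin S$ inert in $F$. Let $\mathbb B_n$ be the quaternion algebra over the finite adèles ramified at $\Sigma$ and at the primes dividing $n$. Call $n$ *definite* if the number of ramified primes is odd, and *indefinite* otherwise.

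The algebra $\mathbb B_n\otimes F$ is independent of $n$. We fix identifications which are the identity away from $n$ and send the maximal order at $\ell\mid n$ into $\mathrm M_2(O_{F,\ell})$. Let $H_n\subset G$ be the unit groups of $\mathbb B_n$ and $\mathbb B_n\otimes F$ modulo their centres.

The group $G$ gives a totally definite Shimura set $Z'$ and a totally indefinite Shimura surface $X$. The group $H_n$ gives a Shimura set $Z_n$ if $n$ is definite, and a Shimura curve $Y_n$ otherwise. We fix neat levels at $S_0$, that of $H_n$ being contained in that of $G$. Outside $S$ we use maximal orders. By Skolem–Noether, these objects and the Hirzebruch–Zagier maps $\zeta\colon Z_n\to Z'$ and $\zeta\colon Y_n\to X$ do not depend on the choice of rational structures.

**Proposition 2.1.** *Let $\ell\notin S$ be inert in $F$ and prime to $n$. The following hold, compatibly with Hecke correspondences and changes of level away from $\ell$.*

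1. *$X$ has good reduction. Its supersingular locus consists of two families $C^\bullet_z,C^\circ_z$ $(z\in Z')$ of projective lines over $\mathbb F_{\ell^2}$, and $\mathrm{Fr}_\ell$ exchanges $C_z^\bullet$ and $C_z^\circ$. The intersection matrix is $\left(\begin{smallmatrix}-2\ell&\mathsf T_\ell\\ \mathsf T_\ell&-2\ell\end{smallmatrix}\right)$, where $\mathsf T_\ell$ is the Hecke operator.*
2. *If $n$ is indefinite, $Y_n$ has good reduction. Its supersingular points are defined over $\mathbb F_{\ell^2}$ and indexed by $Z_{n\ell}$, and $\zeta^*C_z^\bullet=\sum_{\zeta(y)=z}y$.*
3. *If $n$ is definite, $Y_{n\ell}$ has a regular semistable model, split over $\mathbb F_{\ell^2}$. Its components are projective lines $C_y^\bullet,C_y^\circ$ $(y\in Z_n)$, with intersection matrix $\left(\begin{smallmatrix}-\ell-1&\mathsf T_\ell\\ \mathsf T_\ell&-\ell-1\end{smallmatrix}\right)$. The map $\zeta$ sends $C_y^?$ isomorphically onto $C^?_{\zeta(y)}$.*

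This is [Liu16, §§2.3–2.5], written there for $\Gamma_0$-levels; see [TX19, LT20] for general quaternionic surfaces. Each assertion combines supersingular uniformization [RZ96, Theorem 6.30] with a statement about $\ell$-divisible groups. It is therefore unaffected by the level and ramification away from $\ell$, and it passes to the quotient by the centre.

### 2.2. Good primes and cohomology

**Definition 2.2.** A prime $p\ge5$ outside $S_0$ is *good* if:

* **(P1)** the image of $\Gamma_F$ on $A[p]$ contains $\mathrm{SL}(A[p])$, and its image on $E[p]\oplus A[p]\oplus A^\theta[p]$ contains $\mathrm{SL}(E[p])\times1\times1$, where $A^\theta$ is the conjugate curve;
* **(P2)** some inert prime $q_0\notin S$ satisfies $q_0^2\not\equiv1$ and $a_{q_0}(A)\not\equiv\pm2q_0,\pm(q_0^2+1)\pmod p$.

**Lemma 2.3.** *All but finitely many primes are good. For good $p$, the representation $\bar W=\operatorname{As}A[p](-1)$ is absolutely irreducible, or a sum of absolutely irreducible representations of dimensions $3$ and $1$. Every element outside $\Gamma_F$ has an eigenvalue $\pm1$ on each constituent.*

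*Proof.* Apply [Ser72, Théorèmes 2 and 6] and Faltings's isogeny theorem to $(E,A)$ and $(E,A^\theta)$. Taking commutators gives (P1) for almost all $p$.

For (P2) it suffices, by the Hasse bound, to find an inert $q_0\notin S_0$ with $a_{q_0}(A)\ne\pm2q_0$. If there were none, $\operatorname{As}V_p(A)(-1)$ would have trace $\pm2$ outside $\Gamma_F$. Average this trace over a coset of the reductive identity component of the Zariski closure of the image. The invariants of that component would have dimension at least $2$, which is impossible without complex multiplication.

By Goursat's lemma, the last term of the derived series of the image on $A[p]\oplus A^\theta[p]$ is $\mathrm{SL}_2\times\mathrm{SL}_2$ or the graph of an automorphism. This gives the second assertion. An element outside $\Gamma_F$ has eigenvalues $1,-1,\mu,\mu^{-1}$, and a one-dimensional constituent is self-dual. This gives the third. ∎

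From now on $p$ is good. Let the subscript $\mathfrak m$ denote localization at the spherical Hecke eigenvalues of $E[p]$ or $A[p]$. For any level at $p$, put
$$M_n=\mathbb Z_p[Z_n]_{\mathfrak m},\quad J_n=H^1(\bar Y_n,\mathbb Z_p(1))_{\mathfrak m},\quad M'=\mathbb Z_p[Z']_{\mathfrak m},\quad J'=H^2(\bar X,\mathbb Z_p(1))_{\mathfrak m}.$$
Correspondences act as they do on cycles.

Since $A[p]$ has non-solvable image, $H^i_c(\bar X,\mathbb F_p)_{\mathfrak m}=H^i(\bar X,\mathbb F_p)_{\mathfrak m}$ vanishes for $i\ne2$. This is the theorem of Caraiani–Tamiozzo [CT23] and its quaternionic version; it descends to the adjoint group by Hochschild–Serre and duality. The analogue for $Y_n$, in degree $1$, is standard. Thus $J'$ and $J_n$ are torsion-free and self-dual. By [Liu16, Lemma 3.9] and [Nek18],
$$M'\otimes\bar{\mathbb Q}_p=\bigoplus_{\pi'}\pi'^K,\qquad J'\otimes\bar{\mathbb Q}_p=\bigoplus_{\pi'}\operatorname{As}V_{\pi'}(-1)\otimes\pi'^K,\tag{2.1}$$
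where $K$ is the level and both sums run over the same representations.

## 3. Construction of cohomology classes

We treat two settings together. In the *discrete setting*, $R=\mathbb Z_p$, $T_\sigma=T_p(E)$, $T_\pi=T_p(A)$, and the levels at $p$ are hyperspecial. Its only *classical point* is the identity $x_0$. We now describe the *Hida setting*, in which $p$ is ordinary.

### 3.1. Hida families and Selmer modules

Let $\mathbf G=\mathrm{PGL}_2\times\operatorname{Res}_{F/\mathbb Q}\mathrm{PGL}_2$ over $\mathbb Z_p$, with upper unipotent subgroup $\mathbf N$. Let $t=\operatorname{diag}(p,1)$ in each factor. *Level $r$* means the inverse image of $\mathbf N(\mathbb Z/p^r)$ in $\mathbf G(\mathbb Z_p)$. At this level there are diamond operators and the operators $\mathsf U_v$ at places above $p$, whose product is
$$\mathsf U[x]=\sum_{\nu\in\mathbf N(\mathbb Z_p)/\mathbf N(p\mathbb Z_p)}[x\nu t].$$

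Take the summands on which these operators are congruent to their eigenvalues on the ordinary stabilizations of $\sigma,\pi$. In the Hida setting, $M_n,J_n,M',J'$ denote the inverse limits over $r$ of those summands. Put $\Xi=(1+p\mathbb Z_p)\times(1+pO_F\otimes\mathbb Z_p)$ and $\Lambda=\mathbb Z_p[[\Xi]]$.

By Hida theory [Hid89], each limit is finite free over the Iwasawa algebra of the relevant factor of $\Xi$, and its coinvariants recover level $r$. For $J'$ this uses the vanishing outside degree $2$. The Hecke algebras are étale over weight space at points of weight two.

Let $R$ be the normalization of the component of their completed tensor product through the point $x_0=(\sigma,\pi)$. It carries free rank two representations $T_\sigma,T_\pi$ with cyclotomic determinant, and ordinary lines $T_\sigma^+,T^+_\pi$ at places above $p$. Inertia acts on the quotient lines through the diamond characters.

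A point $x\colon R\to\bar{\mathbb Q}_p$ is *classical* if it has finite order on $\Xi$. It is *generic* if, in addition, it is non-trivial on the factor of $\Xi$ at each place. Generic points are Zariski dense.

In both settings put $W=\operatorname{As}T_\pi(-1)$, $T=T_\sigma\otimes W$ and $\mathcal K=\operatorname{Frac}R$. Write $\mathfrak m$ for the maximal ideal of $R$ and $\bar T=T/\mathfrak mT$. There is a perfect alternating pairing $T\times T\to R(1)$.

In the Hida setting, $T(1)$ is locally a tensor product of three planes. Let $T^+$ be spanned by the tensors with at least two ordinary factors. It is a $\Gamma_{\mathbb Q_p}$-stable Lagrangian summand. Put $T^-=T/T^+$.

**Lemma 3.1.** *If $x$ is generic or $x=x_0$, then $H^0(\mathbb Q_p,T_x^-)=H^1_g(\mathbb Q_p,T^-_x)=0$, where $T_x^-=T^-\otimes_{R,x}\bar{\mathbb Q}_p$. The module $H^1(\mathbb Q_p,T^-)$ is torsion-free.*

*Proof.* At such $x$ the local components are tempered principal series, so $T_x$ is potentially crystalline and pure of weight $-1$. Also $\mathrm{Fil}^0D_{\rm dR}(T_x^-)=D_{\rm dR}(T_x^-)$. The Bloch–Kato dimension formulae give the first assertion.

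As $R$ is normal, the second follows if $T^-\otimes k(\mathfrak P)$ has no invariants for every $\mathfrak P$ of height one. Suppose it has some. One of the four inertia characters of $T^-$ is residually the inverse cyclotomic character, and the other three take values in $\Xi$. Hence $\mathfrak P\cap\Lambda=(\xi-1)$ for some $\xi\in\Xi$ whose first component generates $1+p\mathbb Z_p$ and whose other components are non-trivial. Some finite order character of $\Xi/\overline{\langle\xi\rangle}$ is non-trivial on each factor. It lifts to a generic point $x$ of $R/\mathfrak P$. Then $T_x^-$ has invariants, a contradiction. ∎

Put $\mathcal L_p=H^1_f(\mathbb Q_p,T)$ in the discrete setting, and $\mathcal L_p=\ker(H^1(\mathbb Q_p,T)\to H^1(\mathbb Q_p,T^-))$ in the Hida setting. In both cases $\mathcal L_p$ is saturated, and is its own annihilator over $\mathcal K$.

For $v\in S_0$ put $\mathcal L_v=H^1(\mathbb Q_v,T)$. By purity the local cohomology at $v$ vanishes at $x_0$, and hence over $\mathcal K$.

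Define $\mathrm{Sel}\subset H^1(\Gamma_S,T)$ by the conditions $\mathcal L_v$. Let $\mathcal X$ be the Pontryagin dual of the subgroup of $H^1(\Gamma_S,\operatorname{Hom}_{\rm cont}(T,\mu_{p^\infty}))$ defined by the orthogonal conditions. In the discrete setting, $\mathcal X_{\rm tor}$ is dual to $\mathrm{Sha}_p$.

### 3.2. Integral Tate cycles

Let $\ell\notin S$ be inert, with $a_\ell(A)\not\equiv\pm2\ell\pmod p$. For $\epsilon=\pm1$ define $c_\epsilon\colon M'\to J'$ by $c_\epsilon(z)=[C_z^\bullet]+\epsilon[C_z^\circ]$. At finite level, Proposition 2.1(1) gives
$$\langle c_\epsilon z,c_\epsilon z'\rangle=2\langle(\epsilon\mathsf T_\ell-2\ell)z,z'\rangle.\tag{3.1}$$
The operator on the right is invertible, so $c_\epsilon$ is split injective. Comparing ranks in (2.1), we see that *$c_\epsilon$ is an isomorphism onto the summand of $J'$ on which $\mathrm{Fr}_\ell$ has residual eigenvalue $\epsilon$.*

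Let $M'_R,J'_R$ be the maximal torsion-free quotients of $M'\otimes R$ and $J'\otimes R$, with tensor products over the Hecke algebra.

**Proposition 3.2.** *There is a Galois-equivariant isomorphism $J'_R\simeq W\otimes_RM'_R$ with the following property. For every $\ell$ as above and each $\epsilon$, one has $c_\epsilon(z)=w_\epsilon\otimes z$ for a basis $w_\epsilon$ of $W^{\mathrm{Fr}_\ell=\epsilon}$.*

*Proof.* First fix $\ell$ and arbitrary bases $w_\pm$; their self-pairings are units. At a classical point $x$, (2.1) and Schur's lemma give $c_\pm(z)=u_\pm w_\pm\otimes z$ for scalars $u_\pm$. If $W_x$ is irreducible, the Poincaré pairing is a tensor product of pairings. Then (3.1) shows that $(u_+/u_-)^2$ is the value at $x$ of
$$\beta=\frac{\mathsf T_\ell-2\ell}{-\mathsf T_\ell-2\ell}\cdot\frac{\langle w_-,w_-\rangle}{\langle w_+,w_+\rangle}\in R^\times .$$

A reducible $W_x$ has a character of order at most two as a constituent. So in the Hida setting, the inertia characters at $p$ show that $W_x$ is irreducible for a dense set of classical $x$.

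Whenever there is such a dense set, the kernel of $R[\Gamma_{\mathbb Q}]\to\operatorname{End}W$ kills $J'_R$. Hence $J'_R\otimes\mathcal K=W\otimes\mathcal U$ for a $\mathcal K$-space $\mathcal U$, and $c_\pm=w_\pm\otimes j_\pm$ for isomorphisms $j_\pm$. By density, $j_-^{-1}j_+$ is a scalar with square $\beta$. It is a unit because $R$ is normal. We may therefore arrange that $c_\pm(z)=w_\pm\otimes z$.

In the remaining case $R=\mathbb Z_p$ and $W[1/p]$ has two summands, containing $w_+$ and $w_-$ respectively. Rescaling them gives the same conclusion.

By Lemma 2.3 and Nakayama's lemma, $J'_R$ and $W$ are generated as $R[\Gamma_{\mathbb Q}]$-modules by their $\pm1$-eigenspaces. Thus $J'_R=W\otimes M'_R$. For any other $\ell$, Schur's lemma and density give $c_\epsilon(z)=uw_\epsilon\otimes z$ with $u\in\mathcal K$. Since $c_\epsilon$ maps onto the eigenspace, $uM'_R=M'_R$, so $u$ is a unit. ∎

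A Hecke-equivariant map $f\colon M'\to R$ therefore gives $\varphi_f=\mathrm{id}\otimes f\colon J'\to W$.

### 3.3. Hirzebruch–Zagier classes

Let $\Delta_{n,0}$ be the graph of $\zeta$ at hyperspecial level. Put $d=\operatorname{disc}F$ and $\gamma=\bigl(1,\left(\begin{smallmatrix}1&\sqrt d\\0&1\end{smallmatrix}\right)\bigr)\in\mathbf G(\mathbb Z_p)$. For $r\ge1$, take $Z_n$ or $Y_n$ with principal level $p^r$ and push it forward by $x\mapsto x\gamma t^r$. This gives a cycle $\Delta_{n,r}$ on $Z_n\times Z'$ or $Y_n\times X$ at level $r$. We denote the two components of this map by $\delta$ and $\zeta$; the first is finite étale.

After localization, $\Delta_{n,r}$ defines an element of $M_n\otimes M'$ or, by Hochschild–Serre, of $H^1(\mathbb Q,J_n\otimes J')$.

In the Hida setting, let $\alpha_1$ be the unit root of $E$. Let $\alpha_2,\alpha_3$ (or just $\alpha_2$) be those of $A$, and let $\alpha$ be the product of all of them. Put
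$$\mathcal E=\Bigl(1-\frac p\alpha\Bigr)\prod_{i=1}^3\Bigl(1-\frac{\alpha_i^2}\alpha\Bigr)\quad(p\text{ split}),\qquad \mathcal E=\Bigl(1-\frac p\alpha\Bigr)(1-\alpha_1^{-2})\Bigl(1-\frac{\alpha_1}{\alpha_2}\Bigr)\quad(p\text{ inert}).$$
By the Weil bounds, $\mathcal E\neq0$.

**Lemma 3.3.** *For $r\ge1$, the image of $\Delta_{n,r+1}$ at level $r$ is $\mathsf U\Delta_{n,r}$. The value of $\alpha^{-1}\Delta_{n,1}$ on the ordinary stabilizations of spherical eigenforms is $\mathcal E$ times the value of $\Delta_{n,0}$ on those eigenforms.*

*Proof.* The points $0,\sqrt d,-\sqrt d$ are distinct modulo $p$. So, modulo $p$, the Lie algebra of $\gamma^{-1}\mathrm{PGL}_2\gamma$ is complementary to the lower Borel subalgebra of $\operatorname{Lie}\mathbf G$. The same is true of $\operatorname{Lie}\mathbf N$. The two groups therefore give representatives for the same cosets in $\mathbf G(p^r)/\mathbf G(p^{r+1})$. This is the first assertion.

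For the second, view a spherical form $h$ as a function on the vertices of a tree. Its stabilization is $(v\to w)\mapsto h(w)-\alpha_i^{-1}h(v)$. Passing from $\Delta_{n,0}$ to $\Delta_{n,1}$ replaces $v$ by all triples of distinct edges from $v$ if $p$ splits. If $p$ is inert, it replaces $v$ by all pairs of a rational and a non-rational edge.

By invariance, moving some factors from $v$ to a common rational neighbour gives the same sum as moving the other factors. Let $a_i$ be the Hecke eigenvalues. Inclusion–exclusion gives the multiplier
$$\prod_i(\alpha_i-\alpha_i^{-1})-\sum_i(\alpha_i-\alpha_i^{-1})\Bigl(a_i-\frac{a_j}{\alpha_k}-\frac{a_k}{\alpha_j}+\frac{p+1}{\alpha_j\alpha_k}\Bigr)+2\Bigl(p+1-\sum_i\frac{a_i}{\alpha_i}+\sum_i\frac{a_i}{\alpha_j\alpha_k}-\frac{p+1}\alpha\Bigr)$$
in the split case, where $\{i,j,k\}=\{1,2,3\}$. In the inert case it gives $(\alpha_1-\alpha_1^{-1})(a_2-a_1-(p^2-p)/\alpha_2)$. Substitute $a_i=\alpha_i+p/\alpha_i$, or $a_2=\alpha_2+p^2/\alpha_2$ at an inert place. Both expressions become $\alpha\mathcal E$. ∎

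Put $\Delta_n=\Delta_{n,0}$ in the discrete setting and $\Delta_n=(\mathsf U^{-r}\Delta_{n,r})_r$ in the Hida setting. Write $R_k=R/\mathfrak m^k$, and use the subscript $k$ for reduction modulo $\mathfrak m^k$.

**Definition 3.4.** A *test datum* consists of a Hecke-equivariant map $f\colon M'\to R$ together with

* a Hecke-equivariant map $g\colon M_1\to R$, in even type;
* a Hecke- and Galois-equivariant map $\psi\colon J_1\to T_\sigma$, in odd type.

Set $\lambda=(g\otimes f)\Delta_1$ or $\kappa=(\psi\otimes\varphi_f)\Delta_1$. For fixed $f$, the same formulae define $\lambda(g)\in R_k$ and $\kappa(\psi)\in H^1(\mathbb Q,T_k)$ for maps $g\colon M_n\to R_k$ and $\psi\colon J_n\to T_{\sigma,k}$ that are equivariant away from $n$.

At a classical point, $\lambda$ is a trilinear period, so Ichino's formula relates its square to the central $L$-value. By étaleness, the stabilization of every discrete test datum is, up to non-zero scalars, the specialization of a Hida test datum.

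## 4. Congruences of Hirzebruch–Zagier classes

In this chapter we prove congruence formulae that can be iterated.

### 4.1. Raising levels

**Definition 4.1.** An inert prime $\ell\notin S$ is *$k$-admissible of sign $\epsilon$* if it satisfies the conditions imposed on $q_0$ in (P2), and $\operatorname{tr}(\mathrm{Fr}_\ell\mid T_\sigma)\equiv\epsilon(\ell+1)\pmod{\mathfrak m^k}$.

For such $\ell$, the restriction of $T_k$ to $\Gamma_{\mathbb Q_\ell}$ is the sum of $T_{\sigma,k}\otimes w_\epsilon\simeq R_k\oplus R_k(1)$ and a module without cohomology. We obtain unramified and singular coordinates
$$(u_\ell,s_\ell)\colon H^1(\mathbb Q_\ell,T_k)\xrightarrow{\sim}R_k^2 .$$
The Tate pairing makes this a hyperbolic plane with isotropic axes.

Let $n$ be definite and prime to $\ell$, and let $g\colon M_n\to R_k$ be equivariant. Work at a finite level through which $g$ factors. The component group $\Phi$ of the Jacobian of $Y_{n\ell}$ consists of the multidegrees of degree zero on each connected component, modulo the image of the intersection matrix. By Proposition 2.1(3), $(g,\epsilon g)$ kills that image, so it defines a map $\Phi\to R_k$.

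**Lemma 4.2.** *There is a unique equivariant $\psi\colon J_{n\ell}\to T_{\sigma,k}$ such that the composite*
$$\Phi\to H^1(I_\ell,J_{n\ell})^{\mathrm{Fr}_\ell^2}\xrightarrow{\psi}H^1(I_\ell,T_{\sigma,k})^{\mathrm{Fr}_\ell^2}\simeq R_k$$
*is $(g,\epsilon g)$. Here the first arrow is induced by the Kummer map.*

*Proof.* Put $J=J_{n\ell}\otimes R_k$, with tensor product over the Hecke algebra. By Eichler–Shimura and Chebotarev, each Galois element satisfies on $J$ its characteristic polynomial on $T_{\sigma,k}$. The quotient of $R_k[\Gamma_{\mathbb Q}]$ by these relations is $\operatorname{End}T_{\sigma,k}$: this is [BLR91] over the residue field, and follows over $R_k$ by Nakayama's lemma. Hence $J=T_{\sigma,k}\otimes\mathcal U$, and equivariant maps $\psi$ correspond to linear forms on $\mathcal U$.

By Grothendieck's description of the component group, $H^1(I_\ell,J_{n\ell})=J_{n\ell}(-1)_{I_\ell}$ contains $\Phi_{\mathfrak m}$. The element $\mathrm{Fr}_\ell^2$ acts by $1$ on $\Phi_{\mathfrak m}$ and by $\ell^{-2}$ on the quotient. Since $p\nmid\ell^2-1$, the module $\Phi_{\mathfrak m}$ is the module of $\Gamma_{\mathbb Q_{\ell^2}}$-coinvariants of $J_{n\ell}(-1)$. Coinvariants commute with tensor products, so $\Phi\otimes R_k=\mathcal U$. ∎

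In the other direction, let $n$ be indefinite and prime to $\ell$. Given $\psi\colon J_n\to T_{\sigma,k}$, the Abel–Jacobi map on supersingular points defines
$$g\colon M_{n\ell}\to H^1(\mathbb F_{\ell^2},J_n)\xrightarrow{\psi}H^1(\mathbb F_{\ell^2},T_{\sigma,k})\simeq R_k.\tag{4.1}$$
This map is equivariant, and $g\circ\mathrm{Fr}_\ell=\epsilon g$. Both constructions commute with changes of level and with reduction of $k$.

### 4.2. Congruence formulae

**Theorem 4.3.** *Let $n\ell$ be a square-free product of $k$-admissible primes.*

1. *If $n$ is indefinite and $g$ is obtained from $\psi$ by (4.1), then $u_\ell(\kappa(\psi))\doteq\lambda(g)$.*
2. *If $n$ is definite and $\psi$ is obtained from $g$ by Lemma 4.2, then $s_\ell(\kappa(\psi))\doteq\lambda(g)$.*
3. *If $n$ is indefinite, then $\kappa(\psi)$ is unramified outside $S$ and $n$, and $u_v(\kappa(\psi))=0$ for all $v\mid n$.*

*Proof.* Work at a finite level through which all maps factor modulo $\mathfrak m^k$. The factor $\mathsf U^{-r}$ contributes a unit. Regard $f$ as an element of $R_k[Z']$, so that $\lambda(g)\doteq g(\delta_*\zeta^*f)$.

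By (3.1) and the isomorphism following it, the $w_\epsilon$-coordinate of $\varphi_f$ is a unit times $\langle\,\cdot\,,c_\epsilon(f)\rangle$. Lift the divisor class $c_\epsilon(f)$ from the special fibre to an étale cohomology class $\tilde c$ on the model of $X$ over $\mathbb Z_{\ell^2}$. Hochschild–Serre is multiplicative, as in [Liu16, §§4.4–4.5]. So the $w_\epsilon$-component of $\kappa(\psi)$ over $\mathbb Q_{\ell^2}$ is, up to a unit, the image under $\psi$ of the Abel–Jacobi class of $\delta_*\zeta^*\tilde c$.

In (1), Proposition 2.1(2) shows that $\delta_*\zeta^*\tilde c$ specializes to the divisor $(1+\epsilon\mathrm{Fr}_\ell)\delta_*\zeta^*f$. Its image under (4.1) is $2g(\delta_*\zeta^*f)$.

In (2), over the strict henselization, $H^2$ of the regular model is identified with the group of multidegrees and is spanned by classes of sections. So the singular part of the Abel–Jacobi class is the Kummer image of the multidegree. By Proposition 2.1(1) and (3), this multidegree is
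$$(\epsilon\mathsf T_\ell-2\ell)\cdot(\delta_*\zeta^*f,\ \epsilon\,\delta_*\zeta^*f),$$
where $\mathsf T_\ell$ now denotes the eigenvalue on $f$. Applying $(g,\epsilon g)$ gives a unit times $g(\delta_*\zeta^*f)$.

For (3), purity shows that $H^1(\mathbb Q_v,J_n\otimes J')$ is torsion for $v\notin S$. If $v\nmid n$, it therefore maps to zero in the torsion-free group $H^1(I_v,J_n\otimes J')$.

If $v\mid n$, consider the map $J_n\otimes J'\to T_k\to R_k$ defining $u_v$. Frobenius has eigenvalues $\pm v$ on the toric part of $J_n$, and its square is $1$ on the unramified quotient $J''$. By admissibility the map factors through the summand of $J''\otimes J'$ with residual eigenvalue $1$. By §3.2 this summand is a lattice with trivial action. Its $H^1$ is torsion-free, so $u_v(\kappa(\psi))=0$. ∎

## 5. Bounding Selmer groups

We now let $k$ tend to infinity and prove Theorems 1.1–1.3.

### 5.1. Patched Selmer complexes

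Fix a non-principal ultrafilter on the positive integers. Limits along it define a homomorphism $\prod_kR_k\to R$. A *limit prime* is a sequence $\mathbf l=(\ell_k)$ with $\ell_k$ $k$-admissible of a fixed sign. A *chain* $\mathbf n$ is a finite ordered set of limit primes whose $k$-th terms are distinct; let $n_k$ be their product.

Since $\bar T$ has no invariants and $p$ is odd, $R\Gamma(\Gamma_{Sn_k},T_k)$ has a minimal free model $P_k$ in degrees $1,2$. Its ranks are bounded, because each admissible prime increases $\dim H^1$ of $\bar T$ by at most one. Taking limits of matrices gives a complex $P_{\mathbf n}$ over $R$.

Maps and homotopies pass to the limit in the same way. Poitou–Tate duality thus gives a triangle
$$P_{\mathbf n}\to L\to P_{\mathbf n}^\vee[-2],\qquad L=\bigoplus_{v\in S}R\Gamma(\mathbb Q_v,T)\oplus\bigoplus_{\mathbf l\in\mathbf n}\bigl(R\oplus R^2[-1]\oplus R[-2]\bigr).\tag{5.1}$$
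Its two arrows are transposes under local duality $L\simeq L^\vee[-2]$.

Localize at a prime $\mathfrak P$ of height one, and put $D=R_{\mathfrak P}$. For a saturated submodule $\mathcal L\subset H^1(L)$, let $Q_{\mathcal L}$ be the cone of $H^0(L)\oplus\mathcal L[-1]\to L$. Let $C(\mathcal L)$ be the fibre of $P_{\mathbf n}\to Q_{\mathcal L}$. Local duality identifies $Q_{\mathcal L}^\vee[-2]$ with $H^0(L)\oplus\mathcal L^\perp[-1]$. The octahedral axiom and (5.1) then give
$$C(\mathcal L^\perp)\simeq C(\mathcal L)^\vee[-3].\tag{5.2}$$

The complex $Q_{\mathcal L}$ starts in degree $1$, where its cohomology is torsion-free. Together with (5.2), this shows that $C(\mathcal L)$ has a free model in degrees $1,2$. It also shows that $H^1(C(\mathcal L))$ injects into $H^1(P_{\mathbf n})$, even after derived tensor product with $k(\mathfrak P)$.

Let $C_{\mathbf n}$ correspond to the conditions $\mathcal L_v$ at $S$ and $u_{\mathbf l}=0$ at $\mathbf l\in\mathbf n$. It is self-dual. For the empty chain, its cohomology groups are $\mathrm{Sel}_{\mathfrak P}$ and $\mathcal X_{\mathfrak P}$, by Poitou–Tate duality [Nek06]. Write $e(C)$ for the length of $H^2(C)_{\rm tor}$.

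**Lemma 5.1.** *Let $\mathbf{nl}$ be a chain.*

1. *Let $\mathbf k$ be $\mathcal K$ or $k(\mathfrak P)$. If $u_{\mathbf l}$ is non-zero on $H^1(C_{\mathbf n}\otimes\mathbf k)$, then its kernel is $H^1(C_{\mathbf{nl}}\otimes\mathbf k)$.*
2. *Let $\{C',C''\}=\{C_{\mathbf n},C_{\mathbf{nl}}\}$, and suppose $H^1(C')=0$. Then $H^1(C'')$ is free of rank one. A generator has exactly one non-zero coordinate $c$ at $\mathbf l$, and $e(C')=e(C'')+2\operatorname{ord}_{\mathfrak P}c$.*

*Proof.* Let $C_{\rm str}$ and $C_{\rm rel}$ have conditions $0$ and $D^2$ at $\mathbf l$. They are dual to each other. The condition $s_{\mathbf l}=0$ gives back $C_{\mathbf n}$, which has Euler characteristic zero.

In (1), let $r=\dim H^1(C_{\mathbf n}\otimes\mathbf k)$. Then $C_{\rm str}\otimes\mathbf k$ has Betti numbers $r-1,r$. By duality, $H^1(C_{\rm rel}\otimes\mathbf k)$ has dimension $r$, so it equals $H^1(C_{\mathbf n}\otimes\mathbf k)$. This proves (1).

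In (2), the same count shows that $H^1(C_{\rm rel})$ has rank one. By (5.1), its local image is isotropic and so lies on an axis. Since $H^1(C')=0$, we get $H^1(C_{\rm rel})=H^1(C'')$ and $c\ne0$. The comparison triangles give exact sequences
$$0\to D/c\to H^2(C')\to H^2(C_{\rm rel})\to0,\qquad0\to D/c\to H^2(C_{\rm str})\to H^2(C'')\to0.$$
Finally, $e(C_{\rm str})=e(C_{\rm rel})$ by (5.2). ∎

Start with a test datum, and apply the two constructions of §4.1 alternately along a chain, for each $k$. In the limit we obtain $\lambda_{\mathbf n}\in R$ or $\kappa_{\mathbf n}\in H^1(P_{\mathbf n})$. According as $\mathbf n$ is indefinite or definite, Theorem 4.3 gives
$$u_{\mathbf l}(\kappa_{\mathbf n})\doteq\lambda_{\mathbf{nl}}\qquad\text{or}\qquad s_{\mathbf l}(\kappa_{\mathbf{nl}})\doteq\lambda_{\mathbf n}.\tag{5.3}$$

**Lemma 5.2.** *We have $\kappa_{\mathbf n}\in H^1(C_{\mathbf n})$ and $\kappa\in\mathrm{Sel}$.*

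*Proof.* By Theorem 4.3(3), only the condition at $p$ remains. Fix a classical point $x$. By control, the specialization of $\mathrm{loc}_p\kappa_{\mathbf n}$ modulo $p^j$ is the image of a cycle class of a level $r$ depending only on $x$.

The extension defined by that cycle class is de Rham [NN16]. It becomes semistable over an extension of $\mathbb Q_p$ depending only on $r$, because its two constituents do. Its Hodge–Tate weights lie in a fixed interval.

By T. Liu's theorem [Liu07], a lattice is semistable if all its reductions are subquotients of semistable lattices with weights in a fixed interval. Thus the specialization at $x$ lies in $H^1_g$. In the discrete setting, $H^1_g=H^1_f$ by purity. In the Hida setting, Lemma 3.1 shows that the image in $H^1(\mathbb Q_p,T^-)$ vanishes at a dense set of points. It is therefore torsion, and hence zero. ∎

### 5.2. Choice of auxiliary primes

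An element of order prime to $p$ in $\mathrm{SL}(E[p])\times1\times1$ lifts to a Galois element acting trivially on $W$: take the prime-to-$p$ part of any lift. As $\mathrm{SL}_2(\mathbb F_p)$ is perfect, the lift can be chosen trivial on all quadratic fields. These lifts span $\operatorname{End}T_\sigma$, and one of them acts on $T_\sigma$ by $-1$.

Similarly, modifying $\mathrm{Fr}_{q_0}$ and taking prime-to-$p$ parts gives elements $\tau_\pm$ with the following properties:

* $\tau_\epsilon$ has eigenvalue $\epsilon$ on $T_\sigma$;
* $\tau_+$ and $\tau_-$ act identically on $W$;
* they agree with $\mathrm{Fr}_{q_0}$ on $\bar W$, on $\mu_p$, and on quadratic fields unramified at $q_0$.

**Lemma 5.3.** *Let $\mathfrak Q$ be any prime of $R$. A non-zero $s\in H^1(P_{\mathbf n}\otimes k(\mathfrak Q))$ determines a non-zero subrepresentation $W_s\subset W\otimes k(\mathfrak Q)$, on which $\tau_+$ has an eigenvalue $\epsilon\in\{\pm1\}$. For any such $\epsilon$ there is a limit prime $\mathbf l$ of sign $\epsilon$ with $u_{\mathbf l}(s)\ne0$.*

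*The same $\mathbf l$ can be chosen for two classes admitting the same $\epsilon$, possibly with different $\mathfrak Q$. We can also require that each $\ell_k$ have the same Frobenius as $q_0$ on $\bar W$, on $\mu_p$ and on a given quadratic field $F'$ unramified at $q_0$.*

*Proof.* Map $P_k$ quasi-isomorphically to continuous cochains. Taking limits turns $s$ into a cocycle on $\mathcal G=\prod_k\Gamma_{\mathbb Q}$.

This cocycle is not a coboundary. Indeed, the map from $P_k^1\oplus T_k$ to $1$-cochains, using the coboundary on $T_k$, is injective modulo $\mathfrak m$. It is therefore split injective after evaluation at a bounded number of group elements. This persists in the limit and after any change of coefficients.

Let $\mathcal N_k$ be the kernel of the action on $T_{\sigma,k}$, $W_k$ and $FF'$, and put $\mathcal N=\prod_k\mathcal N_k$. The group $\mathcal G/\mathcal N$ has a central element acting on $T$ by $-1$, so $s|_{\mathcal N}\ne0$. The span of $s(\mathcal N)$ is Galois stable. By the remarks above it has the form $T_\sigma\otimes W_s$. Reducing $W_s$ along a valuation ring dominating $R/\mathfrak Q$ and applying Lemma 2.3 gives an eigenvalue $\pm1$.

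Let $\mathrm{pr}$ be the projection of $T$ onto the line fixed by $\tau_\epsilon$. The set of $\nu\in\mathcal N$ with $\mathrm{pr}\,s(\nu\tau_\epsilon)=0$ is empty or a coset of a subgroup of index at least $p$. Two such sets cannot cover $\mathcal N$. Choose $\nu=(\nu_k)$ outside them.

By Chebotarev, choose $\ell_k\nmid n_k$ with Frobenius in $\mathcal N_k\tau_\epsilon$, and so close to $\nu_k\tau_\epsilon$ that the finitely many cochains from $P_k^1$ take the same values on both. Then $u_{\mathbf l}(s)\doteq\mathrm{pr}\,s(\nu\tau_\epsilon)\neq0$. ∎

### 5.3. Proof of Theorems 1.1 and 1.2

Suppose that $\lambda_{\mathbf n}\ne0$ and $H^1(C_{\mathbf n}\otimes\mathcal K)\neq0$. Choose $\mathbf l$ with $u_{\mathbf l}$ non-zero on this space. Lemma 5.1(1) gives $s_{\mathbf l}(\kappa_{\mathbf{nl}})=0$, contrary to (5.3). So $\lambda_{\mathbf n}\ne0$ implies $H^1(C_{\mathbf n})=0$.

If $\kappa\neq0$, it is non-torsion, since $H^1(P_\emptyset)$ is torsion-free. Choose $\mathbf l$ with $u_{\mathbf l}(\kappa)\ne0$. Then $\lambda_{\mathbf l}\ne0$, so $H^1(C_{\mathbf l})=0$, and $\mathrm{Sel}$ has rank one. By self-duality, $\mathcal X$ has the same rank as $\mathrm{Sel}$. This proves the assertions on ranks.

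Call a chain *regular* if it is definite with $H^1(C_{\mathbf n})=0$, or indefinite with $H^1(C_{\mathbf n})$ of rank one. Its *defect*, in $\mathbb Z\cup\{\infty\}$, is respectively
$$2\operatorname{ord}_{\mathfrak P}\lambda_{\mathbf n}-e(C_{\mathbf n})\qquad\text{or}\qquad2\operatorname{length}\bigl(H^1(C_{\mathbf n})/D\kappa_{\mathbf n}\bigr)-e(C_{\mathbf n}).$$
By (5.3) and Lemma 5.1(2),
$$\text{regular chains }\mathbf n\text{ and }\mathbf{nl}\text{ have the same defect.}\tag{5.4}$$

The empty chain is regular. Let $\mathbf n$ be regular with $H^1(C_{\mathbf n}\otimes k(\mathfrak P))\ne0$, and choose a non-zero class $s$ in this space. If $\mathbf n$ is indefinite, take $s$ to be the reduction of a generator of $H^1(C_{\mathbf n})$. Choose $\mathbf l$ with $u_{\mathbf l}(s)\ne0$. By Lemma 5.1, $\mathbf{nl}$ is regular and the residual dimension drops by one.

We eventually reach a regular chain with $C_{\mathbf n}$ acyclic. It is definite, and its defect is $2\operatorname{ord}_{\mathfrak P}\lambda_{\mathbf n}\ge0$. By (5.4), the empty chain has non-negative defect. ∎

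### 5.4. Proof of Theorem 1.3

Let $C^+_{\mathbf n}$ be the Greenberg complex over $R$. It is defined like $C_{\mathbf n}$, with local quotient $R\Gamma(\mathbb Q_p,T^-)$ at $p$ and no condition at $S_0$.

Over the regular local ring $\mathcal O$, the local complexes at $S_0$ are acyclic. By Lemma 3.1 and duality [Nek06], $C^+_\emptyset\otimes\mathcal O$ is self-dual and lies in degrees $1,2$. It localizes to $C_\emptyset$ at primes of height one, and the $H^1$ of its residual fibre is $H^1_f(\mathbb Q,V)$. If this space has dimension $r$, the complex is therefore given by an $r\times r$ matrix $B$ with entries in $\mathfrak n$.

We may assume that $\lambda$ or $\kappa$ is non-zero. In even type, Theorem 1.2 gives $\det B\mid\lambda^2$. Hence $r\le2\operatorname{ord}\lambda$.

In odd type, $B$ has corank one. Let $y,y'$ be primitive generators of the kernels of $B$ and its transpose. Self-duality gives $\operatorname{ord}y=\operatorname{ord}y'$. The adjugate of $B$ is $h\,y\,{}^ty'$, where $h$ generates the characteristic ideal of $(\operatorname{coker}B)_{\rm tor}$. Its entries lie in $\mathfrak n^{r-1}$. Write $\kappa=cy$. Theorem 1.2 gives $h\mid c^2$, so
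$$r-1\le\operatorname{ord}h+2\operatorname{ord}y\le2\operatorname{ord}\kappa.\qquad∎$$

## 6. Equality in the case of base change

In this chapter we assume the hypotheses of Theorem 1.5. Write $N=N^+N^-$ according as the prime factors are split or inert in $F$. Then $\Sigma$ consists of the primes dividing $N^-$, and
$$\bar T=\bar T'\oplus E^F[p],\qquad\bar T'=E[p]\otimes\operatorname{Sym}^2A^\flat[p](-1).$$

### 6.1. A second quadratic field

Fix $q_0$ as in the proof of Lemma 2.3. The root number of $E$ is $-1$ [Liu16, proof of Corollary 1.20]. By [FH95], there is a real quadratic field $F'$ such that:

* one prime $q\mid N$ is inert in $F'$;
* the other primes dividing $Nq_0$ split in $F'$;
* $L(E^{F'},1)\ne0$.

The pair $(E,A^\flat_{F'})$ then has non-zero central value. Enlarge $S_0$ to contain the primes ramified in $F'$; this does not change the Selmer modules.

Since the local components of $\sigma$ are irreducible, we can choose a factorizable integer-valued $f$ in $\pi$, spherical outside $S_0$, on which every local invariant form is non-zero against the new vector of $\sigma$. Choose $f'$ for $F'$ in the same way. By [Ich08], the period $P'$ of $f'$ against the primitive new vector $g_E$ is a non-zero integer.

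Let $p$ be ordinary for $E$ and large in terms of these choices. In particular, $p$ is good for both pairs, $p\nmid P'$, and $E[p]$ is ramified at all primes dividing $N$.

We may also assume that $\bar T$ has no local cohomology at $S_0$. By duality it suffices that it have no invariants there. This holds for large $p$, because the Frobenius eigenvalues on inertia invariants are reductions of finitely many Weil numbers of non-zero weight.

Call a $1$-admissible prime $\ell$ *special* if it has sign $-1$, splits in $F'$, and satisfies $(\ell,a_\ell(A))\equiv(q_0,a_{q_0}(A))\pmod p$. For a product $n$ of distinct special primes, let $\mathrm{Sel}_n(E^F[p])$ be the $p$-Selmer group with the condition at each $\ell\mid n$ replaced by $u_\ell=0$.

**Proposition 6.1.** *For all sufficiently large $p$ as above, the following holds. If $\mathrm{Sel}_n(E^F[p])=0$, then $n$ is definite, and $(\bar g\otimes f)\Delta_{n,0}\neq0$ for every non-zero eigenfunction $\bar g\colon Z_n\to\mathbb F_p$ of Eichler level $N^+$ attached to $E[p]$.*

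*Proof.* By [DT94], there is a newform $h$ of weight $2$ and level $\Gamma_0(Nn)$ congruent to $E$ modulo a prime $\varpi$ above $p$. It has $a_\ell(h)=-1$ for $\ell\mid n$. Let $t_\ell$ be the largest $j$ such that its Galois representation modulo $\varpi^j$ is unramified at $\ell$. Put $t(n)=\sum_{\ell\mid n}t_\ell$. Valuations below are taken at $\varpi$.

*Step 1: twisted $L$-values.* The $\varpi$-Selmer group of the twist $h^F$ is the scalar extension of $\mathrm{Sel}_n(E^F[p])$ [GP12], so it vanishes. We use the theorem of Kato and Skinner–Urban in the form [Ski16, Theorem B]. It applies to an ordinary weight two newform of level prime to $p$ whose residual representation is irreducible and is ramified at a prime exactly dividing the level. It says that the valuation of the normalized central value is the length of the Selmer group plus the Tamagawa exponents. Hence
$$\operatorname{ord}\bigl(L(h^F,1)/\Omega^+_{h^F}\bigr)\le t(n).$$
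In particular $h^F$ has root number $+1$. Since $h$ has root number $-1$, the integer $N^-n$ has an odd number of prime factors. Thus $n$ is definite.

The twist of the primitive plus modular symbol of $h$ is again primitive. Indeed, twisting twice gives $d$ times its depletion at the primes dividing $d$, and this is non-zero modulo $\varpi$ by Ihara's lemma [Wil95, Chapter 2]. So $\Omega^+_{h^F}\doteq\Omega_h^+$. Birch's formula shows that $L(h^{F'},1)/\Omega_h^+$ is integral. Therefore, provided the denominator is non-zero,
$$\operatorname{ord}\bigl(L(h^F,1)/L(h^{F'},1)\bigr)\le t(n).\tag{6.1}$$

*Step 2: norms.* Let $g$ and $g'$ be the primitive new vectors of $h$ on the definite algebras of discriminants $N^-n$ and $q$. Let $\eta_h$ be the congruence number of $h$ at level $Nn$.

The representation $E[p]$ is surjective and ramified at all primes dividing $N$, and $p\nmid\ell^2-1$ for $\ell\mid n$. By [PW11, Theorems 6.2 and 6.8] (see also [Zha14, Theorem 6.4]), the mod $\varpi$ eigenspace containing $g$ is a line, and $\operatorname{ord}\langle g,g\rangle=\operatorname{ord}\eta_h-t(n)$.

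For $g'$, localize the Tate module of $J_0(Nn)$ at the maximal ideal of the full Hecke algebra attached to $h$. It is free of rank two [Wil95, Theorem 2.1]. Since $E[p]$ is ramified at $q$, its inertia coinvariants at $q$ are free of rank one. They form the localized character group, that is, the module of the Shimura set of discriminant $q$, on which the pairing is perfect. So multiplicity one also holds for $g'$, and $\langle g',g'\rangle\doteq\eta_h$. Thus
$$\operatorname{ord}\bigl(\langle g,g\rangle/\langle g',g'\rangle\bigr)=-t(n).\tag{6.2}$$

*Step 3: the auxiliary period.* Translate $f'$ at each $\ell\mid n$ by $(1,\operatorname{diag}(\ell,1))\in\mathrm{PGL}_2(\mathbb Q_\ell)^2$. Let $\lambda'$ be its period against $g'$.

By multiplicity one, $g'$ is congruent, up to a unit, to the stabilization of $g_E$ given at each $\ell\mid n$ by $(v\to w)\mapsto g_E(w)+g_E(v)$. Summing over edges, as in Lemma 3.3, gives
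$$\lambda'\doteq P'\prod_{\ell\mid n}2a_\ell(A^\flat)\pmod\varpi .$$
Since $a_\ell(A^\flat)^2=a_\ell(A)+2\ell\not\equiv0$, the period $\lambda'$ is a unit.

*Step 4: comparison.* Put $\lambda_h=(g\otimes f)\Delta_{n,0}$. Apply Ichino's formula [Ich08, Theorem 1.1] to $\lambda_h$ and to $\lambda'$. As $\lambda'\neq0$, we may divide the two identities. The values $L(2,h\times\operatorname{Sym}^2A^\flat)$ and $L(1,\operatorname{Ad}h)$ cancel, leaving
$$\frac{\lambda_h^2}{\lambda'^2}=C\cdot\frac{\langle g,g\rangle}{\langle g',g'\rangle}\cdot\frac{L(h^F,1)}{L(h^{F'},1)}\cdot\prod_{v\in S_0\text{ or }v\mid n}\frac{I_v}{I'_v}.\tag{6.3}$$
Here $I_v,I_v'$ are the normalized integrals of matrix coefficients, including volume factors.

The constant $C$ is independent of $p,n,h$. It is a non-zero algebraic multiple of
$$\frac{\zeta_F(2)\,L(1,\operatorname{Ad}A^\flat\otimes\eta_{F'})}{\zeta_{F'}(2)\,L(1,\operatorname{Ad}A^\flat\otimes\eta_F)},$$
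where $\eta_F,\eta_{F'}$ are the quadratic characters. This is algebraic by the theorems of Siegel and Sturm [Stu89], so $C$ is a unit for large $p$.

We check that the local factors are harmless, uniformly in $n$.

* For $v\mid N$, the local component of $h$ is that of $E$. So $I_v,I_v'$ are fixed non-zero algebraic numbers.
* For the other $v\in S_0$, the Cartan decomposition expresses $I_v,I_v'$ as fixed rational functions of $a_v(h)$ with algebraic coefficients. They are regular at $a_v(E)$ by temperedness, and non-zero there by the choice of $f,f'$. As $a_v(h)\equiv a_v(E)$, they are units for large $p$.
* For $\ell\mid n$, the integral $I_\ell$ is over two cosets in the division algebra. It equals $1-a_\ell(A)/(\ell^2+1)$ times volume and Euler factors. It is thus congruent to a fixed non-zero number depending only on $q_0$.
* For $\ell\mid n$, Macdonald's formula writes $I'_\ell$ as a finite sum of geometric series. So $I'_\ell$ is a universal rational function of $(\ell,a_\ell(A^\flat))$. It is regular at $(q_0,\pm a_{q_0}(A^\flat))$, where the Satake parameters are tempered and distinct. Hence $I_\ell'$ is integral for large $p$.

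Now (6.1)–(6.3) give $\operatorname{ord}\lambda_h\le0$, so $\lambda_h$ is a unit. By Step 2, $\bar g$ is a non-zero multiple of $g$ modulo $\varpi$. ∎

### 6.2. Proof of Theorem 1.5

In the discrete setting, take the test datum consisting of $f$ and a primitive $g$ or $\psi$ of Eichler level $N^+$.

In the Hida setting, the hypotheses on $a$ and $b$ exclude congruences with forms that are Steinberg at a place above $p$. For large $p$ there are no other congruences at our fixed level. By control and étaleness, $R=\Lambda$, and the stabilization of the discrete datum lifts to a Hida datum. The hypotheses also give $\mathcal E\in\mathbb Z_p^\times$ and $H^0(\mathbb Q_p,T^-/\mathfrak m)=0$. Hence $C^+_{\mathbf n}$ localizes to $C_{\mathbf n}$ at every prime of height one, and specializes at $x_0$ to the complex of the discrete setting.

In either setting, let $\bar C_{\mathbf n}$ be the discrete complex reduced modulo $p$. By Theorem 1.1 for $F'$, the $\bar T'$-part of $\bar C_\emptyset$ is acyclic. Special primes do not change this part, because $\bar T'$ has no cohomology at them. So, for a chain of special primes,
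$$H^1(\bar C_{\mathbf n})=\mathrm{Sel}_{n_k}(E^F[p])$$
for all $k$ in a set belonging to the ultrafilter.

Assume that $\mathrm{Sel}$ has rank at most one. We construct a chain of special primes. If $H^1(\bar C_{\mathbf n})\ne0$, choose a non-zero class $s$ in it. If the generic rank is one, also choose a non-zero class $y$ over $\mathcal K$.

Both classes admit the sign $-1$ in Lemma 5.3. For $s$, and for $y$ in the discrete setting, the associated subrepresentation is $\eta_F$. In the Hida setting, $W\otimes\mathcal K$ is irreducible. So there is a special $\mathbf l$ with $u_{\mathbf l}$ non-zero on the chosen classes. By Lemma 5.1, the residual dimension drops by one, and the generic rank alternates between $0$ and $1$.

We reach a chain with $\bar C_{\mathbf n}$ acyclic. By Nakayama's lemma, $C_{\mathbf n}$ is acyclic for every $\mathfrak P$. By Proposition 6.1 this chain is definite. Since types and generic ranks both alternate, all its initial segments are regular.

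Modulo $\mathfrak m$, the eigenforms along the chain have Eichler level $N^+$; in the Hida setting they are the stabilizations of such forms. They remain non-zero. For Lemma 4.2 this is clear. For (4.1) it follows from Ihara's lemma, which says that supersingular divisors generate the non-Eisenstein part of the Jacobian over $\mathbb F_{\ell^2}$ [BD05, §9].

Proposition 6.1 now shows that $\lambda_{\mathbf n}$ is a unit. In the Hida setting we also use Lemma 3.3, whose computation with finite sums is valid modulo $p$. The final defect is therefore zero at every $\mathfrak P$. By (5.4), so is the initial defect. Thus $\lambda$ or $\kappa$ is non-zero, and equality holds. ∎

*Proof of Corollary 1.6.* The hypothesis gives $L'(E^F,1)\ne0$. By Gross–Zagier and Kolyvagin, together with Theorem 1.1 for $F'$, we have $\dim H^1_f(\mathbb Q,V)=1$ for large $p$. This space is $H^1_f(\mathbb Q,V_p(E^F))$. Theorem 1.5(1) gives $\kappa_0\ne0$ for a large $p$ ordinary for $E$.

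The local invariant forms are unique up to scalars and do not vanish at Liu's level [Liu16, §3.4]. So the $E^F$-component of ${}^p\Delta_{E,A}$ is non-zero for this $p$. By [Liu16, Corollary 1.19], it is non-zero for every $p$. ∎
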